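\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}

\title{\bf The angle of repose and the variational limit of the Oslo rice pile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Oslo model of self-organized criticality has a deterministic angle of repose. The steady pile on $L$ sites follows a line of slope $\rho$, with an error of order at most $\sqrt{L\log L}$. The same constant is the critical density of the conservative model on $\Z$, which proves the density conjecture for this model, and independent initial data with finite positive variance do not fixate at the critical point. For an arbitrary source, we show that the rescaled pile converges to the solution of the sandpile problem with gradient constraint $-\partial_xu\le\rho$. The proofs combine a martingale estimate, based on a shear invariance of the random thresholds, with barriers and an energy inequality.
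\end{abstract}

\section{Introduction}

A pile of granular matter of height $u=u(t,x)$, fed by a source $f$, is described in the theory of Prigozhin \cite{P} and of Aronsson, Evans and Wu \cite{AEW} by the variational inequality
\begin{equation}\label{vi}
u(t)\in\K,\qquad \int(\partial_tu-f)(v-u)\ge0,\qquad\forall v\in\K,
\end{equation}
where $\K$ is the convex set of profiles whose slope does not exceed a critical value. Evans and Rezakhanlou \cite{ER} derived such an inequality from a random pile of cubes. In their model, as in (\ref{vi}), the critical slope is one of the data.

This work concerns a pile that selects its own critical slope. The Oslo model was introduced by Christensen, Corral, Frette, Feder and J{\o}ssang \cite{CCFFJ} to describe the experiments on rice piles of \cite{F+}, and it has become a standard example of self-organized criticality. Grains lie in $L$ columns, between a wall and an open edge. When a local slope exceeds a local threshold, equal to $1$ or $2$, one grain moves towards the edge and the threshold is drawn again at random. Dhar \cite{D} characterized the steady state for finite $L$, and the relation with an elastic line in a random medium was described in \cite{PB} and \cite{Pr}. For equally likely thresholds, the simulations of Grassberger, Dhar and Mohanty \cite{GDM} indicate that the mean slope tends to about $1.7326$ as $L\to\infty$. To our knowledge, the existence of this limit has not been proved.

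The explanation of self-organized criticality proposed in \cite{DMVZ} predicts more. The limit should be the density at which the conservative version of the model, with no source and no boundary, passes from fixation to permanent activity. This is the {\em density conjecture}. Fey, Levine and Wilson \cite{FLW} showed that it fails for the deterministic abelian sandpile on several graphs. The closest earlier work is that of Hoffman, Johnson and Junge \cite{HJJ}, who proved it for activated random walk on $\Z$, with exponential bounds for deviations of the order of the size of the system (see also \cite{Fo}). Rigorous results on the pinning and the motion of related interfaces can be found in \cite{DDS} and \cite{BT}.

We prove the existence of the critical slope $\rho$ and the density conjecture for the Oslo model. Our estimates reach the square root of the size of the system, which also allows us to treat the critical point. We then derive (\ref{vi}), with this $\rho$, when grains are dropped anywhere on the pile. Here a new difficulty appears: a falling grain lowers the slope behind it, so the additions do not commute, and each of them may destroy a barrier that was holding the pile. We do not obtain the conjectured order $L^{1/4}$ for the fluctuations of the height (see \cite{GDM}).

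We define $\rho$ as a maximal growth rate of stable functions built site by site, following an idea of \cite{HJJ}. We use the least action principle (see \cite{M} and \cite{FLP}) and the shear invariance known in physics as statistical tilt symmetry (see \cite{NF}). The main observation is that this invariance bounds the increments of a Doob martingale, although a change in one threshold may change the whole configuration. The passage from concentration to a rate for the mean is then similar to the one in first-passage percolation \cite{K}.

Section 2 contains the definitions and the statements, and Section 3 the estimates for stable functions. In Section 4 we apply them to the steady pile and to the conservative system. The limit problem is studied in Section 5, and the convergence to it is proved in Section 6.

\section{Assumptions and main results}

Fix $0<p<1$. Let $\eta_i(h)$, $i,h\in\Z$, be independent random variables, equal to $2$ with probability $p$ and to $1$ otherwise. We write $\Delta g_i=g_{i+1}+g_{i-1}-2g_i$.

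A pile on $L$ sites is given by nonnegative integer heights $H_1,\ldots,H_L$. We set $H_{L+1}=0$ and $z_i=H_i-H_{i+1}$. If the site $i$ has already toppled $h_i$ times, it is {\em unstable} when $z_i>\eta_i(h_i)$. It may then {\em topple}: one grain passes from $i$ to $i+1$, or leaves the system if $i=L$. The function $h$ is called the {\em odometer}. We start from the empty pile and, after each addition of a grain, we topple until all sites are stable. The result does not depend on the order of the topplings.

In the classical model all the grains are dropped at the site $1$. The law of the pile after $n$ grains is then the same for all $n\ge L(L+1)$ (see \cite{D} or Section 4). A pile with this law is called the {\em steady pile}.

\begin{thm}\label{steady}
There exists $\rho=\rho(p)$, with $1+p<\rho<2$, having the following property. For each $q>0$ there is a constant $C$ such that, for all large $L$, with probability at least $1-L^{-q}$, the steady pile satisfies
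\begin{equation}\label{line}
\big|H_i-H_j-\rho\,(j-i)\big|\le C\sqrt{(j-i)\log L},\qquad 1\le i<j\le L+1.
\end{equation}
\end{thm}

\begin{cor}\label{cutoff}
Let $d_L(n)$ be the total variation distance between the law of the classical pile after $n$ grains and the law of the steady pile. For each $q>0$ there is a constant $C$ such that, for all large $L$,
\begin{align*}
d_L(n)&\le L^{-q}&&\text{if }\ n\ge\tfrac\rho2L^2+CL^{3/2}\sqrt{\log L},\\
d_L(n)&\ge 1-L^{-q}&&\text{if }\ n\le\tfrac\rho2L^2-CL^{3/2}\sqrt{\log L}.
\end{align*}
\end{cor}

In the {\em conservative model} the slopes are indexed by $\Z$ and have integer initial values $\zeta_i$, independent of $\eta$. The toppling of an unstable site $i$ subtracts $2$ from $z_i$ and adds $1$ to $z_{i-1}$ and to $z_{i+1}$. The system {\em fixates} if, at each site, the number of topplings is bounded over all finite sequences of topplings.

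\begin{thm}\label{density}
Let $(\zeta_i)_{i\in\Z}$ be stationary, ergodic and integrable.
\begin{enumerate}
\item If $\E\zeta_0<\rho$, the system fixates almost surely.
\item If $\E\zeta_0>\rho$, then almost surely it does not fixate.
\item If $\E\zeta_0=\rho$ and the $\zeta_i$ are independent, with finite positive variance, then almost surely it does not fixate.
\end{enumerate}
\end{thm}

We now consider a general source. Let $f_t$, $0\le t\le T$, be a measurable family of nonnegative measures on $[0,1]$, of mass at most $1$, and set
\begin{equation*}
\Phi(t,x)=\int_0^tf_s([0,x])\,ds.
\end{equation*}
As the grains move only to the right, the constraint on the slope is one-sided. We define the closed convex set
\begin{equation*}
\K=\big\{v\in L^2(0,1):\ \rho(1-x)-v(x)\text{ is nonnegative and nonincreasing}\big\},
\end{equation*}
which expresses the conditions $-\partial_xv\le\rho$ and $v(1)\le0$. A family $v(t)\in\K$, with $v(0)=0$, is {\em admissible} if, for every $x\in[0,1]$,
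\begin{equation}\label{adm}
t\longmapsto\Phi(t,x)-\int_0^xv(t)\quad\text{ is nondecreasing}.
\end{equation}
The function in (\ref{adm}) is the mass that has crossed the point $x$. The next statement gives a meaning to (\ref{vi}) for all these sources.

\begin{prop}\label{limit}
There is an admissible family $u$ whose primitive $U(t,x)=\int_0^xu(t)$ is greater than or equal to the primitive of every admissible family. The function $U$ is Lipschitz continuous, and nondecreasing in $t$. If $f\in L^2\big((0,T)\times(0,1)\big)$, then $u$ is the unique solution of (\ref{vi}) in $H^1\big(0,T;L^2(0,1)\big)$ with $u(0)=0$.
\end{prop}

Let $t_n=n/L^2$ and $N=\lfloor TL^2\rfloor$. At the step $n\le N$ we drop a grain at the site $J_n$. The variables $J_n\in\{1,\ldots,L,\infty\}$ are independent of each other and of $\eta$, no grain falls if $J_n=\infty$, and
\begin{equation}\label{source}
\P(J_n\le i)=\phi_i(n):=L^2\big(\Phi(t_n,i/L)-\Phi(t_{n-1},i/L)\big),\qquad 1\le i\le L.
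\end{equation}
We denote by $H(n)$ the stable pile at the end of the step $n$.

\begin{thm}\label{hydro}
Let $u^L(t,x)=L^{-1}H_{\lceil Lx\rceil}\big(\lfloor tL^2\rfloor\big)$ and let $u$ be given by Proposition \ref{limit}. Then, almost surely,
\begin{equation*}
\sup_{0\le t\le T}\big\|u^L(t)-u(t)\big\|_{L^2(0,1)}\underset{L\to\infty}{\longrightarrow}0.
\end{equation*}
\end{thm}

\section{The {\em a priori} estimates for stable functions}

In each of the models above the slopes have the form $z=\Delta(h-F)$, where the integer function $F$ records the initial state and the added grains. Given $F$, and any integer function $g$, we set $z(g)=\Delta(g-F)$ and we say that $g$ is {\em stable at $i$} if $z_i(g)\le\eta_i(g_i)$. We allow $g$ to be negative. It follows from the definition that
\begin{equation}\label{touch}
b\text{ stable at }i,\quad g_i=b_i,\quad g_{i\pm1}\le b_{i\pm1}\qquad\Longrightarrow\qquad g\text{ stable at }i.
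\end{equation}
So the minimum of two stable functions is stable. Also, as long as $h\le b$, a site where $b$ is stable and $h_i=b_i$ cannot topple. Thus an odometer cannot first exceed $b$ at a site where $b$ is stable. This is the {\em least action principle}.

For integers $a,\alpha,\beta$ and $n\ge1$, we define
\begin{equation*}
X(F;a,n;\alpha,\beta)=\max\Big\{\sum_{i=a+1}^{a+n}z_i(g):\ g_a=\alpha,\ g_{a+1}=\beta,\ g\text{ stable at }a+1,\ldots,a+n\Big\}
\end{equation*}
and $X_n=X(0;0,n;0,0)$. The $n$ slopes in the sum may be prescribed arbitrarily, and they determine $g$ on $[a,a+n+1]$. A slope equal to $1$ is always stable, so $n\le X\le 2n$. In particular, the partial sums of the slopes of a maximizer lie in $[-2n,2n]$.

If $\psi$ is a deterministic integer function, the sheared array $\eta^\psi_i(h)=\eta_i(h+\psi_i)$ has the same law as $\eta$. Take $\psi$ equal to $F$ plus an affine function, with $\psi_a=\alpha$ and $\psi_{a+1}=\beta$. The substitution $g\mapsto g-\psi$ shows that
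\begin{equation}\label{law}
X(F;a,n;\alpha,\beta)\text{ depends only on }\eta_{a+1},\ldots,\eta_{a+n}\text{ and has the law of }X_n.
\end{equation}

\begin{prop}\label{X}
The variables $X_n$ have the following properties:
\begin{enumerate}
\item $\E\,e^{\theta(X_n-\E X_n)}\le e^{\theta^2n/8}$ for all $\theta\in\R$, and so $\P\big(|X_n-\E X_n|\ge s\big)\le2e^{-2s^2/n}$;
\item the limit $\rho=\lim\E X_n/n$ exists and, for an absolute constant $C$,
\begin{equation*}
\rho n-C\sqrt{n\log 2n}\le\E X_n\le\rho n;
\end{equation*}
\item $1+p<\rho<2$.
\end{enumerate}
\end{prop}

\noindent{\em Proof of Proposition \ref{X}--1.}

\noindent Let $\mathcal F_i$ be the $\sigma$-algebra generated by the sequences $\eta_1,\ldots,\eta_i$. Fix $1\le i\le n$. For $c=1,2$, let $X^{[c]}$ be the value of $X_n$ when the whole sequence $\eta_i$ is replaced by the constant $c$. These two variables do not depend on $\eta_i$, and
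\begin{equation*}
X^{[1]}\le X_n\le X^{[2]}.
\end{equation*}

Let $\psi_j=(j-i)^+$, so that $\Delta\psi$ is equal to $1$ at $i$ and vanishes elsewhere. The map $g\mapsto g+\psi$ is a bijection from the functions competing for $X^{[1]}(\eta^\psi)$ onto those competing for $X^{[2]}(\eta)$. It adds $1$ to the sum of the slopes. Hence
\begin{equation*}
X^{[2]}(\eta)=X^{[1]}(\eta^\psi)+1.
\end{equation*}
The shear leaves $\eta_1,\ldots,\eta_i$ unchanged and preserves the joint law of the other sequences. Setting $Y=\E[X^{[1]}\,|\,\mathcal F_{i-1}]$, we conclude that
\begin{equation*}
Y\le\E[X_n\,|\,\mathcal F_i]\le Y+1.
\end{equation*}
So, given $\mathcal F_{i-1}$, the $i$-th increment of the martingale $\E[X_n\,|\,\mathcal F_i]$ lies in an interval of length $1$. By Hoeffding's lemma \cite{H}, a centred variable $\xi$ with values in such an interval satisfies $\E e^{\theta\xi}\le e^{\theta^2/8}$. We apply this successively to the $n$ increments. \hfill$\square$

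\vspace{3mm}
\noindent{\em Proof of Proposition \ref{X}--2.}

\noindent Choose an $\mathcal F_n$-measurable maximizer $g$ for $X_n$ and continue it by a maximizer for $X(0;n,m;g_n,g_{n+1})$. By (\ref{law}), $\E X_{n+m}\ge\E X_n+\E X_m$. Hence $\rho$ exists and is equal to $\sup_n\E X_n/n$.

A maximizer for $X_{2n}$ satisfies $|g_{j+1}-g_j|\le4n$, and so $|g_n|,|g_{n+1}|\le4n^2$. Therefore
\begin{equation*}
X_{2n}\le X_n+\max_{|\alpha|,|\beta|\le4n^2}X(0;n,n;\alpha,\beta).
\end{equation*}
By the first part and Jensen's inequality, the maximum of $M$ variables with the law of $X_n$ has mean at most $\E X_n+\sqrt{(n/2)\log M}$. We obtain
\begin{equation*}
\frac{\E X_{2n}}{2n}\le\frac{\E X_n}n+C\sqrt{\frac{\log2n}n},
\end{equation*}
and it remains to sum these inequalities for $n,2n,4n,\ldots$ \hfill$\square$

\vspace{3mm}
\noindent{\em Proof of Proposition \ref{X}--3.}

\noindent The choice $z_i=\eta_i(g_i)$, $i=1,2,3$, gives a sum of mean $3(1+p)$. On the event
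\begin{equation*}
\eta_1(0)=\eta_2(1)=\eta_3(3)=1,\qquad\eta_2(0)=\eta_3(2)=2,
\end{equation*}
this sum is $3$, whereas the slopes $(0,2,2)$ are stable and have sum $4$. So $\rho\ge\E X_3/3>1+p$.

A given sequence of slopes is stable with probability $\prod_i\P(\eta_1(0)\ge z_i)$. Summing over all sequences, we find, for $\theta>0$,
\begin{equation*}
e^{\theta\E X_n}\le\E e^{\theta X_n}\le e^{2\theta n}\Big(p+\frac1{e^\theta-1}\Big)^n.
\end{equation*}
The last bracket is less than $1$ when $\theta$ is large, and so $\rho<2$. \hfill$\square$

\vspace{3mm}

From now on $L$ is large and $\lambda=A\sqrt{\log L}\ge1$. For an integer function $F$ on $\{0,\ldots,L+1\}$, let $\mathcal G(F)$ be the event that
\begin{equation*}
\big|X(F;a,n;\alpha,\beta)-\rho n\big|\le\lambda\sqrt n\qquad\text{whenever }\ 0\le a<a+n\le L,\quad|\alpha|,|\beta|\le L^5.
\end{equation*}
Given $q$, by (\ref{law}) and Proposition \ref{X} we may fix $A$ so that, for every deterministic $F$,
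\begin{equation}\label{good}
\P\big(\mathcal G(F)\big)\ge1-L^{-q}.
\end{equation}

For $0\le i-k<i+k\le L$ and $G=g-F$, we set
\begin{equation*}
D_{i,k}(g)=G_{i+k}+G_{i-k}-2G_i,
\end{equation*}
and we say that $g$ is {\em shallow at $(i,k)$} if $D_{i,k}(g)<\rho k^2-14\lambda k^{3/2}$.

\begin{prop}\label{barrier}
Assume that $\mathcal G(F)$ holds and that $|F|,|g|\le L^3$.
\begin{enumerate}
\item If $g$ is stable at $n$ consecutive sites of $[1,L]$, the sum of its slopes at these sites is at most $\rho n+\lambda\sqrt n$.
\item If $g$ is shallow at $(i,k)$, there exists an integer function $b$ on $[i-k,i+k]$, stable on $(i-k,i+k)$, such that
\begin{equation*}
b_{i-k}\ge g_{i-k},\qquad b_{i+k}\ge g_{i+k},\qquad b_i<g_i.
\end{equation*}
If, in addition, $z(g)\ge0$ on $(i-k,i+k)$, then $b\ge g-k^2$.
\end{enumerate}
\end{prop}

\noindent{\em Proof.} The first assertion follows from the definition of $\mathcal G(F)$.

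For the second, let $P$ be the real function with $\Delta P=\rho$ and $P=G$ at $i\pm k$. Set $a=i-k$ and $n=2k-1$. We define $b_a$ and $b_{a+1}$ by
\begin{equation*}
b_a=g_a,\qquad (b-F)_{a+1}-(b-F)_a=\big\lceil P_{a+1}-P_a+3\lambda\sqrt k\,\big\rceil,
\end{equation*}
and we let $b$ be a maximizer for $X(F;a,n;b_a,b_{a+1})$. The partial sums of its slopes are bounded by $2n$, so $|b|\le CL^4\le L^5$.

The sum of all the slopes of $b$ is at least $\rho n-\lambda\sqrt n$. The sum of the first $m$ is at most $\rho m+\lambda\sqrt n$, and the sum of the others is at most $\rho(n-m)+\lambda\sqrt n$. Hence
\begin{equation*}
\Big|\sum_{j=a+1}^{a+m}z_j(b)-\rho m\Big|\le2\lambda\sqrt n\le3\lambda\sqrt k,\qquad0\le m\le n.
\end{equation*}
All the increments of $b-F-P$ therefore lie in $[0,7\lambda\sqrt k]$. It follows that $b\ge F+P$, which gives the inequalities at $i\pm k$, and that
\begin{equation*}
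b_i\le F_i+P_i+7\lambda k^{3/2}=g_i+\tfrac12\big(D_{i,k}(g)-\rho k^2\big)+7\lambda k^{3/2}<g_i.
\end{equation*}
If $z(g)\ge0$, then $G$ is convex and lies below its chord, while $P$ lies at most $\rho k^2/2\le k^2$ below that chord. So $b\ge F+P\ge g-k^2$. \hfill$\square$

\section{The steady pile and the conservative system}

\noindent{\em Proof of Theorem \ref{steady}.}

\noindent We take $F=0$ and we regard the number of added grains as a boundary value $h_0$. With $h_{L+1}=h_L$, we have $H_i=h_{i-1}-h_i$ and $z=\Delta h$. Let $\mathcal S(n)$ be the set of integer functions $g$ on $\{0,\ldots,L+1\}$ that are stable on $[1,L]$ and satisfy $g_0=n$ and $g_{L+1}=g_L$. By the least action principle, the odometer after $n$ grains is the least nonnegative element of $\mathcal S(n)$.

The set $\mathcal S(n)$ contains the constant $n$ and is closed under minima. Its elements have slopes at most $2$, so they are bounded below by $n-L(L+1)$. Hence it has a least element $g^n$, which coincides with the odometer whenever $g^n\ge0$. This always happens for $n\ge L(L+1)$. By the invariance of the law of $\eta$, the law of $g^n-n$ does not depend on $n$. We may thus represent the steady pile by $H_i=g_{i-1}-g_i$, with $g=g^0$.

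Assume that $\mathcal G(0)$ holds. Then $g$ is nowhere shallow. Otherwise we could replace $g$ by $\min\{g,b\}$ on $[i-k,i+k]$, with $b$ given by Proposition \ref{barrier}, and obtain from (\ref{touch}) a smaller element of $\mathcal S(0)$. On the other hand,
\begin{equation*}
D_{i,k}(g)=\sum_{j=i-k+1}^i(H_j-H_{j+k})\le\rho k^2+\lambda k^{3/2},
\end{equation*}
by the first part of the same proposition. Set $e_j=H_j+\rho j$. These two bounds on $D_{i,k}(g)$ say that the averages of $e$ over two adjacent blocks of $k$ sites of $[1,L]$ differ by at most $14\lambda\sqrt k$.

By successive bisections, every value of $e$ in a block of $2^m$ sites is within $C\lambda2^{m/2}$ of the average over that block. If $1\le i<j\le L$, the interval $[i,j]$ is the union of two intersecting blocks of $2^m\le j-i+1$ sites. Therefore $|e_i-e_j|\le C\lambda\sqrt{j-i}$.

Finally, $1\le H_L\le2$: if $H_L\le0$, we could lower $g_L$ and $g_{L+1}$ by one and remain in $\mathcal S(0)$. This extends the estimate to $j=L+1$, and (\ref{line}) follows from (\ref{good}). \hfill$\square$

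\vspace{3mm}
\noindent{\em Proof of Corollary \ref{cutoff}.}

\noindent Apply (\ref{line}), with $j=L+1$, to the heights of $g^n$ and sum over the sites. With probability at least $1-L^{-q}$, we have $g^n\ge n-\frac\rho2L^2-CL^{3/2}\sqrt{\log L}$. In the first case this gives $g^n\ge0$, so that $g^n$ is the odometer. In the second case, with the same probability, the steady pile contains more than $n$ grains. \hfill$\square$

\vspace{3mm}
\noindent{\em Proof of Theorem \ref{density}.}

\noindent We condition on $\zeta$ and choose an integer function $F$ with $-\Delta F=\zeta$. The system fixates if and only if there is a nonnegative function that is stable on $\Z$. Indeed, such a function bounds every odometer. Conversely, if the system fixates and we visit each site infinitely often, toppling it whenever it is unstable, the odometer converges to such a function.

Suppose that $\E\zeta_0<\rho$ and fix $n$ with $\E X_n>n\,\E\zeta_0$. Start from $g_0=g_1=K$ and extend $g$ to the right, on successive blocks of $n$ sites, by the maximizer of $X$ whose vector of slopes is lexicographically first. By the shear used in (\ref{law}), these vectors are independent and bounded, and their common law depends neither on $K$ nor on $\zeta$. The law of large numbers and the ergodic theorem give
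\begin{equation*}
g_{k+1}-g_k=\sum_{i=1}^k\big(z_i(g)-\zeta_i\big)\underset{k\to\infty}{\longrightarrow}\infty.
\end{equation*}
We extend $g$ to the left in the same way, using $\eta_0,\eta_{-1},\ldots$ The resulting function is stable on $\Z$, and $\inf(g-K)$ is a finite random variable whose law does not depend on $K$. Hence $\P(g\ge0)\to1$ as $K\to\infty$, which proves the first assertion.

Now let
\begin{equation*}
Z_n=\sum_{k=1}^n\sum_{i=1}^k(\zeta_i-\rho).
\end{equation*}
In the two remaining cases, $\limsup n^{-3/2}Z_n=\infty$ almost surely. In the second case this follows from the ergodic theorem. In the third, $n^{-3/2}Z_n$ converges in law to a nondegenerate Gaussian variable. So the upper limit exceeds any given number with positive probability, and then with probability one by Kolmogorov's zero-one law.

Fix integers $\alpha,\beta$. If a nonnegative stable function satisfies $g_0=\alpha$ and $g_1=\beta$, then, for all $n$,
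\begin{equation*}
0\le g_{n+1}\le\beta+n(\beta-\alpha)+\sum_{k=1}^n\big(X(F;0,k;\alpha,\beta)-\rho k\big)^+-Z_n.
\end{equation*}
By Proposition \ref{X}, and in particular because $\E X_k\le\rho k$, the conditional mean of the sum is at most $Cn^{3/2}$. We apply Markov's inequality along a sequence for which $n^{-3/2}Z_n\to\infty$, and we find that such a function exists with probability zero. There are only countably many pairs $(\alpha,\beta)$, so the proof is complete. \hfill$\square$

\section{The variational inequality}

\noindent{\em Proof of Proposition \ref{limit}.}

\noindent Let $U$ be the supremum of the primitives of all admissible families. Since $v=0$ is admissible, $0\le U\le\rho x$. The function $U+\frac\rho2(1-x)^2$ is convex and nonincreasing in $x$, being a supremum of such functions. Hence $U$ is the primitive of a family $u(t)\in\K$, with $|u|\le\rho$ and $u(0)=0$. For $s<t$ we have
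\begin{equation}\label{incr}
0\le U(t,x)-U(s,x)\le\Phi(t,x)-\Phi(s,x)\le t-s.
\end{equation}
The second inequality passes to the supremum. The first holds because an admissible family remains admissible if it is kept constant after the time $s$. This proves the first two assertions.

Assume that $f\in L^2$. A variational inequality of the form (\ref{vi}), on a closed convex subset of a Hilbert space, with square integrable source and initial value in that set, has a unique solution of class $H^1$ in time (\cite{B}, Th\'eor\`eme 3.6). Let $\tilde u$ be this solution, $\tilde U$ its primitive and
\begin{equation*}
Q(t,x)=\int_0^x(f-\partial_t\tilde u),\qquad w=\rho(1-x)-\tilde u.
\end{equation*}
For a.e. $t$, the function $Q(t,\cdot)$ is continuous. The test function $v=\tilde u-\mathbf 1_{(0,x)}$ gives $Q\ge0$. So $\tilde u$ is admissible and $\tilde U\le U$.

The test functions $v=\tilde u\pm w$ give $\int_0^1(f-\partial_t\tilde u)\,w=0$. As $w$ is nonnegative and nonincreasing, we may write $w=\int\mathbf 1_{(0,x)}\,d\mu(x)$, where $\mu=-dw+w(1-)\delta_1$ is a nonnegative measure on $(0,1]$. Thus $\int Q\,d\mu=0$, and $Q(t,\cdot)$ vanishes on the support of $\mu$.

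For $\delta>0$, let
\begin{equation*}
R=U-\tilde U+\delta(x^2-3x),\qquad m(t)=\max_{0\le x\le1}R(t,x).
\end{equation*}
The function $m$ is absolutely continuous and $m(0)=0$. If $m(t)>0$, the maximum is attained at some $x_0\in(0,1]$, and $x_0$ belongs to the support of $\mu$. Otherwise $R(t,\cdot)$ would be strictly convex near $x_0$ if $x_0<1$, and strictly decreasing near $x_0$ if $x_0=1$. Consequently, by (\ref{incr}), for a.e. such $t$,
\begin{equation*}
m(t)-m(t-s)\le(\Phi-\tilde U)(t,x_0)-(\Phi-\tilde U)(t-s,x_0)=s\,Q(t,x_0)+o(s)=o(s),
\end{equation*}
where we used that $\Phi-\tilde U\in H^1\big(0,T;H^1(0,1)\big)$. So $m'\le0$ a.e. where $m>0$, and $m$ vanishes identically. Letting $\delta\to0$, we obtain $U\le\tilde U$. \hfill$\square$

\section{The passage to the limit}

Let $h(n)$ be the odometer at the end of the step $n$ and set, for $0\le i\le L$,
\begin{equation*}
F_i(n)=\#\{m\le n:J_m\le i\},\qquad V_i(n)=\sum_{j=1}^iH_j(n),\qquad a_i(n)=h_i(n)-h_i(n-1).
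\end{equation*}
Now $h_0=0$, and we extend all these functions to $i=L+1$ by their value at $L$. The balance of mass reads $V=F-h$. Hence $z=\Delta(h-F)$ and $0\le h\le F\le N$.

The functions $F(n)$ are independent of $\eta$. By (\ref{good}), with $q=4$, and by the Borel--Cantelli lemma, we may assume that $\mathcal G(F(n))$ holds for all $n\le N$. In this section $C$ depends only on $p$ and $T$.

We fix $k=\lfloor L^{1/4}\rfloor$. A pair $(i,n)$ is called {\em bad} if $i\le2k$, or $i>L-2k$, or $h(n)$ is shallow at $(i,k)$ with respect to $F(n)$. The total number of topplings may be of order $L^3$. We show first that few of them take place where the pile is not critical.

\begin{prop}\label{creep}
$\displaystyle\sum_{(i,n)\ \mathrm{bad}}a_i(n)\le Ck^3L^2$.
\end{prop}

\noindent{\em Proof.} The sites near the two ends contribute at most $4kN$. Fix $i$ with $2k<i\le L-2k$ and let $I=(i-2k,i+2k)$. We divide the steps into {\em epochs}, a new epoch beginning at $n=1$ and whenever $|J_n-i|\le2k$. We regard an epoch as starting just after its first grain, if any, has fallen. During an epoch $\Delta F$ does not change on $I$.

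A site that has just toppled has a nonnegative slope. So, during an epoch, the negative parts $z_j^-$, $j\in I$, do not increase. Let $r$ be their total decrease during the epoch.

Let $n$ be the last step of the epoch for which $(i,n)$ is bad, if there is one. Let $h^0$ be the odometer at the start of the epoch and $d=h(n)-h^0\ge0$. We claim that
\begin{equation}\label{small}
d_j\le k^2\qquad\text{for some }j\in(i-k,i+k).
\end{equation}
If some slope in this interval is negative at the end of the step $n$, that site has not toppled during the epoch, and (\ref{small}) holds. Otherwise, apply Proposition \ref{barrier} to $g=h(n)$. If (\ref{small}) were false, we would have $h^0\le h(n)-k^2\le b$ on $(i-k,i+k)$. Up to the step $n$ the odometer does not exceed $b$ at $i\pm k$. The least action principle would then give $h_i(n)\le b_i$, which is a contradiction.

On $I$, the function $\Delta d$ is the change of the slope, and the final slopes are at most $2$. Hence
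\begin{equation*}
\sum_I(\Delta d)^+\le8k+r.
\end{equation*}
Suppose that the site $j$ of (\ref{small}) satisfies $j\le i$, the other case being symmetric. Since $d_{j-k}\ge0$, some increment of $d$ between $j-k$ and $j$ is at most $k$. All the increments between $j$ and $i$ are then at most $9k+r$, and so
\begin{equation*}
d_i\le10k^2+kr.
\end{equation*}
This bounds the contribution of the site $i$ during the epoch.

There are at most $L+5kN$ pairs formed by a site and one of its epochs. No toppling increases any $z_j^-$, and a falling grain increases at most one of them, by one unit. So the total decrease of all the $z_j^-$ over the whole evolution is at most $N$, and the sum of $r$ over all sites and epochs is at most $4kN$. The conclusion follows. \hfill$\square$

\vspace{3mm}
\noindent{\em Proof of Theorem \ref{hydro}.}

\noindent Let $U^L(t,x)=\int_0^xu^L(t)$. We have $U^L(t_n,i/L)=L^{-2}V_i(n)$ and $0\le u^L\le2$. We prove that $U^L\to U$ uniformly.

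\vspace{2mm}
{\em The upper bound.} By Proposition \ref{barrier}--1,
\begin{equation*}
H_i(n)-H_j(n)\le\rho(j-i)+\lambda\sqrt L,\qquad 1\le i<j\le L+1.
\end{equation*}
So $\rho(1-x)-u^L(t)$ is uniformly within $o(1)$ of a nonnegative nonincreasing function. Setting $U^*=\limsup_LU^L$, we deduce that $U^*+\frac\rho2(1-x)^2$ is Lipschitz, convex and nonincreasing in $x$.

By (\ref{source}) and Hoeffding's inequality, almost surely $L^{-2}F_i(n)-\Phi(t_n,i/L)\to0$, uniformly in $n$ and in $1\le i\le L$. As $h$ is nondecreasing in time, we have, uniformly in $x$ and in $s<t$,
\begin{equation}\label{equi}
U^L(t,x)-U^L(s,x)\le\Phi(t,x)-\Phi(s,x)+o(1)\le t-s+o(1).
\end{equation}
Therefore $U^*$ is the primitive of an admissible family, and $U^*\le U$. We use this at the points of a finite grid, together with (\ref{incr}), (\ref{equi}) and the Lipschitz bounds in $x$, and we obtain $U^L\le U+o(1)$ uniformly.

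\vspace{2mm}
{\em The lower bound.} We make room in the gradient constraint by multiplying $u$ by a factor less than one, as is done for test functions in \cite{RS}. Let $\eps=15\lambda/\sqrt k$, which tends to zero, and set
\begin{equation*}
\underline V_i(n)=(1-\eps)L^2U(t_n,i/L),\quad 0\le i\le L,\qquad\underline V_{L+1}=\underline V_L.
\end{equation*}
Since $u(t)\in\K$, and by (\ref{incr}), we have $\underline V_i-\underline V_{i-1}\le2L$ and, whenever the indices are in range,
\begin{equation}\label{sub}
-\Delta\underline V_i\le2,\qquad 2\underline V_i-\underline V_{i+k}-\underline V_{i-k}\le(1-\eps)\rho k^2,\qquad\underline V_i(n)-\underline V_i(n-1)\le\phi_i(n).
\end{equation}
Let $W=\underline V-V$ and $y_i=W_i-W_{i-1}$.

We denote by $\Pi$ the orthogonal projection of $\R^L$ onto the cone $\{\pi_1\ge\cdots\ge\pi_L\ge0\}$, and we set
\begin{equation*}
\mathcal E(y)=\tfrac12|\Pi y|^2.
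\end{equation*}
This is half the squared distance to the polar cone. So $\mathcal E$ is convex and its gradient is the $1$-Lipschitz map $\Pi$. Write $\pi=\Pi y$, $\pi_{L+1}=0$ and $\nu_i=\pi_i-\pi_{i+1}\ge0$. The cone is generated by the indicator vectors of the intervals $[1,i]$, so the projection satisfies
\begin{equation}\label{kkt}
S_i:=W_i-\sum_{j=1}^i\pi_j\le0,\qquad\nu_iS_i=0.
\end{equation}
In particular, $\pi_1$ is zero or an average of some of the $y_j$, so that $\pi_1\le2L$.

Suppose that $\nu_i(n)>0$. By (\ref{kkt}), $S$ attains its maximum over $\{0,\ldots,L+1\}$ at $i$, and $W-S$ is concave. This has two consequences. First, if $2k<i\le L-2k$, then $W_{i+k}+W_{i-k}\le2W_i$, and (\ref{sub}) gives
\begin{equation*}
D_{i,k}\big(h(n)\big)\le(1-\eps)\rho k^2<\rho k^2-14\lambda k^{3/2}.
\end{equation*}
So $(i,n)$ is bad in all cases. Second, $\Delta S_i\le0$, that is,
\begin{equation*}
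\nu_i\le-\Delta W_i=-\Delta\underline V_i-z_i\le2-z_i.
\end{equation*}
If $a_i(n)>0$, then $z_i\ge0$ at the end of the step. We have thus shown that
\begin{equation}\label{flux}
\sum_{i=1}^L\nu_i(n)\,a_i(n)\le2\sum_{i:\ (i,n)\text{ bad}}a_i(n).
\end{equation}

Let $\xi_i(n)=\phi_i(n)-\mathbf 1_{\{J_n\le i\}}$, with $\xi_0=0$, and let $y'$ be the vector of the increments of $W(n-1)+\xi(n)$. Then $|y'-y(n-1)|\le2$, and a summation by parts gives
\begin{equation*}
\mathcal E(y')\le\mathcal E\big(y(n-1)\big)+\sum_i\nu_i(n-1)\,\xi_i(n)+2.
\end{equation*}
By (\ref{sub}), $W(n)\le W(n-1)+\xi(n)+a(n)$. The convexity of $\mathcal E$ yields
\begin{equation*}
\mathcal E\big(y(n)\big)-\mathcal E(y')\le\pi(n)\cdot\big(y(n)-y'\big)\le\sum_i\nu_i(n)\,a_i(n).
\end{equation*}

The sums $\sum_i\nu_i(n-1)\xi_i(n)$ are martingale differences for the filtration generated by $\eta,J_1,\ldots,J_n$, and they are bounded by $\pi_1(n-1)\le2L$. By Hoeffding's lemma and the Borel--Cantelli lemma, almost surely, for large $L$, all their partial sums are at most $CL^2\sqrt{\log L}$. We add the last two inequalities over the steps, starting from $y(0)=0$. From (\ref{flux}) and Proposition \ref{creep} we obtain
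\begin{equation*}
\max_{n\le N}\mathcal E\big(y(n)\big)\le Ck^3L^2.
\end{equation*}
By (\ref{kkt}), $W_i(n)\le\sqrt L\,|\pi(n)|\le Ck^{3/2}L^{3/2}\le CL^{15/8}$. Hence, uniformly,
\begin{equation*}
U^L\ge U-CL^{-1/8}\sqrt{\log L}.
\end{equation*}

\vspace{2mm}
{\em The convergence of the heights.} The slopes are at most $2$ and their sum is nonnegative, so $\sum_i|z_i|\le4L$. The functions $u^L(t)$ and $u(t)$ are therefore uniformly bounded and have uniformly bounded variation. An integration by parts gives
\begin{equation*}
\big\|u^L(t)-u(t)\big\|^2_{L^2(0,1)}\le C\,\big\|U^L(t)-U(t)\big\|_{L^\infty(0,1)},
\end{equation*}
and the right hand side tends to zero uniformly in $t$. \hfill$\square$

\end{document}
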